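\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\begin{document}

\title{The F-conjecture on $\Mbar_{0,n}$ holds up to a constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H10 (primary), 14C20, 14E30, 39B82}

\begin{abstract}
The F-conjecture, recently disproved by Alexeev, predicted that every curve on $\Mbar_{0,n}$ is equivalent to a nonnegative combination of one-dimensional boundary strata. We prove that it holds up to a constant independent of $n$: every curve of $\kappa_1$-degree $e$ is equivalent to a combination of such strata whose coefficients have absolute values summing to at most $100e$. It follows that a divisor is ample whenever its degrees on these strata are positive and differ by at most two percent. We also give versions for cycles of any dimension and for moduli spaces of any genus.
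\end{abstract}
\maketitle

\section{Introduction}\label{sec:Intro}

The one-dimensional boundary strata of $\Mbar_{0,n}$ are called \textit{F-curves}. Their classes $F_\Pi$ are indexed by the partitions $\Pi$ of $\{1,\ldots,n\}$ into four nonempty parts. The F-conjecture, which goes back to Fulton and Faber, asserts that these classes generate the cone of curves. Equivalently, a divisor should be ample as soon as it is positive on every F-curve. Gibney, Keel and Morrison \cite{GKM} showed that this would determine the ample cone of $\Mbar_{g,n}$ in every genus. The conjecture is true for $n\le7$ \cite{KM} and for $n=8$ \cite{FM}. Very recently, Alexeev \cite{Alexeev0,Alexeevp} showed that it is false for large $n$, in every characteristic.

In this paper we ask how much the F-curves do know about the ample cone. The natural point of reference is the ample class $\kappa:=\kappa_1$, which has degree $1$ on every F-curve. The number of F-curve classes and the Picard number both grow exponentially with $n$. Nevertheless, the F-curves detect ampleness in a neighborhood of $\kappa$ whose size is independent of $n$.

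\smallskip

\noindent\textbf{Theorem A.} (Theorem \ref{thm:Main}\ref{it:Ample}.) \textit{Let $n\ge4$, and let $D$ be a divisor class on $\Mbar_{0,n}$ such that
\[
1\le D\cdot F\le 1.02\qquad\text{for every F-curve $F$.}
\]
Then $D$ is ample, and $D$ is a positive combination of the boundary divisors.}

\smallskip

Some upper bound is necessary. Indeed, if $D$ is nonnegative on F-curves but not nef, then for small $\epsilon>0$ the class $D+\epsilon\kappa$ is positive on F-curves but not nef.

\subsection{How far is the F-conjecture from being true?}
Theorem A comes from a statement about all curves.

\smallskip

\noindent\textbf{Theorem B.} (Theorem \ref{thm:Main}\ref{it:Curves},\ref{it:Inequality}.) \textit{Let $n\ge4$, and let $C$ be an effective curve on $\Mbar_{0,n}$. There are rational numbers $a_\Pi$ such that
\[
[C]=\sum_\Pi a_\Pi F_\Pi\qquad\text{and}\qquad\sum_\Pi\abs{a_\Pi}\le100\,(\kappa\cdot C).
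\]
Equivalently, every divisor class $D$ satisfies $\abs{D\cdot C}\le100\,(\kappa\cdot C)\max_\Pi\abs{D\cdot F_\Pi}$.}

\smallskip

Any expression for $[C]$ in terms of F-curves has $\sum a_\Pi=\kappa\cdot C$. So Theorem B with $1$ in place of $100$ is exactly the F-conjecture. By Alexeev's results, the best constant valid for all $n$ is greater than $1$. Theorem B shows that it is finite. We do not determine its value.

Theorem B can be read in the coordinates introduced by Ramadas \cite{Ramadas}, whose paper was our starting point. For a set $T$ of markings, let $\kappa^T$ be the pullback of $\kappa$ from $\Mbar_{0,T}$. Ramadas proved that the classes $\kappa^T$ with $\abs T\ge4$ even are a basis of the rational divisor class group. Moreover, $\kappa^T\cdot F_\Pi$ is $1$ if $T$ meets every part of $\Pi$, and is $0$ otherwise. The F-conjecture therefore asked for a positive measure on four-part partitions under which the partitions with all parts meeting $T$ have mass $\kappa^T\cdot C$, for every $T$. Theorem B provides a signed measure with this property, whose total variation is at most $100$ times its total mass.

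The closest earlier results valid for all $n$ are criteria involving the coefficients of a divisor. Keel--McKernan \cite{KM} and Farkas--Gibney \cite{FG} proved the F-conjecture for the divisors $K+\sum a_I\Delta_I$ with $0\le a_I\le1$, where $K$ is the canonical class and the $\Delta_I$ are the boundary divisors. Further criteria are due to Gibney \cite{Gibney} and Fedorchuk \cite{Fedorchuk}. The hypothesis of Theorem A involves only the degrees on F-curves.

\subsection{The dual statement and the proof of Theorem \ref{thm:Main}}
Gibney, Keel and Morrison proposed to prove the F-conjecture by writing each divisor that is nonnegative on F-curves as an effective sum of boundary divisors, and then restricting to the boundary. Pixton \cite{Pixton} showed that such an expression need not exist. We follow the same strategy, but we control the sizes of the coefficients rather than their signs. Recall that
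\begin{equation}\label{eq:kappa}
\kappa=\sum w(I)\Delta_I,\qquad w(I):=\frac{(\abs I-1)(n-\abs I-1)}{n-1}.
\end{equation}

\smallskip

\noindent\textbf{Theorem C.} (Theorem \ref{thm:boundary}.) \textit{For $n\ge4$, every divisor class $D$ on $\Mbar_{0,n}$ has an expression $D=\sum c_D(I)\Delta_I$, depending linearly and $S_n$-equivariantly on $D$, with
\[
\abs{c_D(I)}\le100\,w(I)\max_\Pi\abs{D\cdot F_\Pi}.
\]}

\smallskip

As in \cite{Fedorchuk}, we view the coefficients of a divisor as a function on subsets of the markings. The degrees on F-curves are third differences of this function, and the relations among boundary divisors are quadratic functions. So we must approximate a set function with bounded third differences by a quadratic one. For sequences, this is the subject of a classical theorem of Whitney \cite{Whitney}. For set functions with bounded second differences, it is the subject of the theorem of Kalton and Roberts \cite{KR}. We use neither theorem directly. We take the quadratic coefficients to be averaged second differences, as in least-squares approximation on the cube \cite{HH}. The error at a set $I$ is then unchanged by symmetrizing over $I$, which reduces its estimation to a problem about sequences. The resulting bound is linear in $\abs I$ and independent of $n$. This is exactly the growth that \eqref{eq:kappa} allows.

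\subsection{Higher dimension and higher genus}
Since the Chow ring of $\Mbar_{0,n}$ is generated by divisors \cite{Keel}, a cycle class is determined by its intersection numbers with products of divisors. The linearity in Theorem C lets us compute all of these numbers from F-curves.

\smallskip

\noindent\textbf{Theorem D.} (Theorem \ref{thm:cycles}.) \textit{Let $n\ge4$, and let $Z$ be an effective $d$-cycle on $\Mbar_{0,n}$. There are rational numbers $a_{\Pi_1,\ldots,\Pi_d}$ with $\sum\abs{a_{\Pi_1,\ldots,\Pi_d}}\le100^d\,(\kappa^d\cdot Z)$ such that, for all divisor classes $D_1,\ldots,D_d$,
\[
D_1\cdots D_d\cdot Z=\sum_{\Pi_1,\ldots,\Pi_d}a_{\Pi_1,\ldots,\Pi_d}\,(D_1\cdot F_{\Pi_1})\cdots(D_d\cdot F_{\Pi_d}).
\]}

\smallskip

For $d\ge2$ one could ask for more: that $[Z]$ itself be a combination of $d$-dimensional boundary strata, with coefficients whose absolute values sum to at most $c_d\,(\kappa^d\cdot Z)$ for some constant $c_d$. We do not prove this.

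Finally, let $j:\Mbar_{0,g+n}\to\Mbar_{g,n}$ be the map that attaches a pointed nodal cubic at each of $g$ markings. Combining Theorem A with \cite{GKM} gives an ampleness criterion in every genus.

\smallskip

\noindent\textbf{Theorem E.} (Theorem \ref{thm:Main}\ref{it:Genus}.) \textit{Suppose that the characteristic is not $2$ and that $g+n\ge4$. Let $D$ be a divisor class on $\Mbar_{g,n}$ that is positive on all one-dimensional boundary strata. If $1\le j^*D\cdot F\le1.02$ for every F-curve $F$ on $\Mbar_{0,g+n}$, then $D$ is ample.}

\subsection*{Notation and conventions}
We work over an algebraically closed field of any characteristic. Cycles and Chow groups have rational coefficients. We write $[n]=\{1,\ldots,n\}$, and $I^c$ for the complement of $I\subseteq[n]$. In a sum over boundary divisors, each divisor $\Delta_I=\Delta_{I^c}$ appears once. The symbol $\E$ denotes expectation. We assume $n\ge4$ whenever the genus is zero.

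\section{Divisor classes and curve classes on $\Mbar_{0,n}$}\label{sec:classes}

Set $\cA^1_n:=A^1(\Mbar_{0,n})$ and $\cA_{1,n}:=A_1(\Mbar_{0,n})$. By Keel \cite{Keel}, the space $\cA^1_n$ is spanned by the boundary divisors $\Delta_I$ with $2\le\abs I\le n-2$, the space $\cA_{1,n}$ is spanned by the classes $F_\Pi$, and the intersection pairing between the two is perfect. In particular, a divisor class is determined by its degrees on F-curves. We also use two standard computations. First, $\Delta_I\cdot F_\Pi$ is $1$ if $I$ is a union of two parts of $\Pi$, is $-1$ if $I$ or $I^c$ is a part of $\Pi$, and is $0$ otherwise \cite{KM}. Second, $\kappa\cdot F_\Pi=1$ for all $\Pi$; see \cite[Lemma 2.6]{Ramadas}.

\begin{Def}
For $D\in\cA^1_n$ and $\gamma\in\cA_{1,n}$, set
\[
\norm D:=\max_\Pi\abs{D\cdot F_\Pi},\qquad
\norm\gamma_1:=\min\Big\{\sum_\Pi\abs{a_\Pi}\;\Big|\;\gamma=\sum_\Pi a_\Pi F_\Pi\Big\}.
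\]
\end{Def}

By linear programming duality, the minimum is attained at rational $a_\Pi$, and
\begin{equation}\label{eq:dual}
\norm\gamma_1=\max\{D\cdot\gamma\mid\norm D\le1\}.
\end{equation}

\subsection{Set functions and the intersection pairing}

\begin{Def}
A \textit{boundary function} is a function $b$ from subsets of $[n]$ to $\Q$ such that $b(I)=b(I^c)$ for all $I$, and $b(I)=0$ whenever $\abs I\le1$. We set $D_b:=\sum b(I)\Delta_I$. For any set function $b$ and pairwise disjoint $A,B,X\subseteq[n]$, we set
\[
\partial_{A,B}b(X):=b(X\cup A\cup B)-b(X\cup A)-b(X\cup B)+b(X).
\]
\end{Def}

Every divisor class is $D_b$ for some boundary function $b$.

\begin{lem}\label{lem:differences}
Let $b$ be a boundary function, and let $A,B,X\subseteq[n]$ be pairwise disjoint. Set $Y=(A\cup B\cup X)^c$. Then
\[
\partial_{A,B}b(\emptyset)-\partial_{A,B}b(X)=
\begin{cases}
D_b\cdot F_{\{A,B,X,Y\}}&\text{if $A,B,X,Y$ are all nonempty,}\\
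0&\text{otherwise.}
\end{cases}
\]
In particular, $\abs{\partial_{A,B}b(\emptyset)-\partial_{A,B}b(X)}\le\norm{D_b}$.
\end{lem}

\begin{proof}
Since $b(\emptyset)=0$ and $b(A\cup B\cup X)=b(Y)$, the left side equals
\[
b(A\cup B)+b(A\cup X)+b(B\cup X)-b(A)-b(B)-b(X)-b(Y).
\]
If the four sets are nonempty, this is $D_b\cdot F_{\{A,B,X,Y\}}$ by the formula for $\Delta_I\cdot F_\Pi$. If one of them is empty, then its term is zero and the other six terms cancel in pairs.
\end{proof}

We call a set function \textit{quadratic} if it is a polynomial of degree at most two in the indicator variables $\mathbf 1_{i\in I}$. If $Q$ is quadratic, then $\partial_{A,B}Q(X)$ does not depend on $X$. By Lemma \ref{lem:differences}, a quadratic boundary function $Q$ therefore has $D_Q=0$.

This also verifies \eqref{eq:kappa}. On proper nonempty subsets, $w(I)=\abs I\abs{I^c}/(n-1)-1$, and this vanishes on singletons. In the seven-term expression above, the quadratic term contributes $0$ and the constant term contributes $-3+4=1$. So $\sum w(I)\Delta_I$ has degree $1$ on every F-curve.

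\begin{lem}\label{lem:relation}
Let $P(I)=\sum_{\{i,j\}\subseteq I}p_{ij}$, where the $p_{ij}$ are rational numbers indexed by unordered pairs of distinct elements of $[n]$. Suppose that $P([n])=0$. Then
\[
Q(I):=\frac{(\abs{I^c}-1)\,P(I)+(\abs I-1)\,P(I^c)}{n-2}
\]
is a boundary function, and $D_Q=0$.
\end{lem}

\begin{proof}
The formula shows that $Q(I)=Q(I^c)$, and that $Q$ vanishes on singletons and on $\emptyset$. Set $r(I)=\sum_{i\in I}\sum_{j\ne i}p_{ij}$. Then $P(I^c)=P([n])-r(I)+P(I)=P(I)-r(I)$. Hence
\[
Q(I)=P(I)-\frac{(\abs I-1)\,r(I)}{n-2},
\]
which is quadratic.
\end{proof}

\subsection{Restricting to boundary strata}

A closed boundary stratum $X$ is isomorphic to $\prod_v\Mbar_{0,n_v}$, where $v$ runs over the vertices of its dual tree and $n_v$ is the valence of $v$. We allow $X=\Mbar_{0,n}$. The factors with $n_v=3$ are points, and we omit them. The Picard group of $X$ is the direct sum of the Picard groups of the factors. So for $D\in\cA^1_n$ we can write $D|_X=\sum_v\mathrm{pr}_v^*D_v$, where $D_v\in\cA^1_{n_v}$ depends linearly on $D$.

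\begin{lem}\label{lem:restrict}
For each $v$ we have $\norm{D_v}\le\norm D$. If $D=\kappa$, then $D_v$ is the class $\kappa$ of $\Mbar_{0,n_v}$.
\end{lem}

\begin{proof}
Let $F$ be an F-curve in the factor indexed by $v$. Its product with a zero-dimensional stratum in each other factor is an F-curve $F'$ of $\Mbar_{0,n}$, and $D_v\cdot F=D\cdot F'$. Both claims follow.
\end{proof}

\section{Main results and proofs}\label{sec:Proofs}

\subsection{The set-up}

Let $S$ be a uniformly random subset of $[n]$. Set $\epsilon_i=1$ if $i\in S$, and $\epsilon_i=-1$ otherwise. The $\epsilon_i$ are independent uniform signs, so their squarefree monomials are orthonormal.

\begin{Def}\label{def:P}
For a boundary function $b$ and a subset $I\subseteq[n]$, set
\[
H_I:=\sum_{\{i,j\}\subseteq I}\epsilon_i\epsilon_j,\qquad
P_b(I):=4\,\E\big[H_I\,b(S)\big].
\]
\end{Def}

Thus $P_b(I)=\sum_{\{i,j\}\subseteq I}p_{ij}$, where $p_{ij}=4\,\E[\epsilon_i\epsilon_j\,b(S)]$. Conditioning on $S\smallsetminus\{i,j\}$ shows that $p_{ij}$ is the average of $\partial_{\{i\},\{j\}}b(X)$ over all $X\subseteq[n]\smallsetminus\{i,j\}$.

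\subsection{A preliminary lemma and the main estimate}

The following lemma is the simplest case of Whitney's inequality.

\begin{lem}\label{lem:chord}
Let $m\ge1$ and $\phi:\{0,\ldots,m\}\to\Q$. Suppose that
\[
\abs{\phi(x-t)-2\phi(x)+\phi(x+t)}\le\eta
\]
whenever the three arguments lie in $\{0,\ldots,m\}$. Then $\phi$ differs everywhere by at most $\eta$ from the affine function that agrees with it at $0$ and $m$.
\end{lem}

\begin{proof}
Subtracting that affine function, we may assume $\phi(0)=\phi(m)=0$. Choose $x$ maximizing $\abs{\phi(x)}$, and take $t=\min(x,m-x)$. One of $\phi(x\pm t)$ is zero, and the other has absolute value at most $\abs{\phi(x)}$. Hence $2\abs{\phi(x)}\le\abs{\phi(x)}+\eta$.
\end{proof}

\begin{prop}\label{prop:estimate}
For every boundary function $b$ and every nonempty $I\subseteq[n]$,
\[
\abs{b(I)-P_b(I)}\le25\,(\abs I-1)\,\norm{D_b}.
\]
\end{prop}

\begin{proof}
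Set $k=\abs I$ and $M=\norm{D_b}$. If $k=1$, then $b(I)=P_b(I)=0$. If $I=\{i,j\}$, then $b(I)=\partial_{\{i\},\{j\}}b(\emptyset)$, so $\abs{b(I)-P_b(I)}\le M$ by Lemma \ref{lem:differences}. From now on, assume $k\ge3$.

\smallskip

\noindent\textbf{Step 1: Symmetrizing.} For $0\le x\le k$, let $u_0(x)$ be the average of $b(X)$ over the subsets $X\subseteq I$ of size $x$. Let $u_1(x)$ be the average of $b(X\cup T)$ over the same $X$ and all $T\subseteq I^c$. Then
\begin{equation}\label{eq:values}
u_0(0)=u_0(1)=0,\qquad u_0(k)=b(I),\qquad u_1(x)=\E\big[b(S)\;\big|\;\abs{S\cap I}=x\big].
\end{equation}
For a sequence $u$, and nonnegative integers $s,t,x$ with $s+t+x\le k$, set
\[
\partial_{s,t}u(x):=u(x+s+t)-u(x+s)-u(x+t)+u(x),\qquad\beta(s,t):=\partial_{s,t}u_0(0).
\]
Choose disjoint subsets $A,B,X\subseteq I$ of sizes $s,t,x$ uniformly at random. Any union of some of these three sets is uniformly distributed among the subsets of $I$ of its size. We average the inequality of Lemma \ref{lem:differences} over the triples $(A,B,X)$. We also average it over the triples $(A,B,X\cup T)$, where $T$ is an independent uniformly random subset of $I^c$. This gives
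\begin{equation}\label{eq:averaged}
\abs{\partial_{s,t}u_\nu(x)-\beta(s,t)}\le M\qquad\text{for $\nu=0,1$.}
\end{equation}

\smallskip

\noindent\textbf{Step 2: Finding a common quadratic term.} Set $m=\lfloor k/2\rfloor$ and $\theta=\beta(m,m)/m^2$. Fix $0\le s\le m$, and consider the function $\phi(x)=\beta(s,x)$ on $\{0,\ldots,m\}$. We have $\phi(0)=0$ and
\[
\phi(x-t)-2\phi(x)+\phi(x+t)=\partial_{s,t}u_0(x)-\partial_{s,t}u_0(x-t).
\]
By \eqref{eq:averaged}, the right side has absolute value at most $2M$. Lemma \ref{lem:chord} then gives
\[
\Big\lvert\beta(s,x)-\frac xm\,\beta(s,m)\Big\rvert\le2M\qquad\text{for $0\le s,x\le m$.}
\]
Since $\beta$ is symmetric, two applications of this bound give $\abs{\beta(t,t)-\theta t^2}\le4M$ for $0\le t\le m$.

Now set $e_\nu(x)=u_\nu(x)-\theta\binom x2$. If $0\le x-t\le x+t\le k$, then $t\le m$, so
\[
\abs{e_\nu(x-t)-2e_\nu(x)+e_\nu(x+t)}=\abs{\partial_{t,t}u_\nu(x-t)-\theta t^2}\le5M.
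\]
Let $\ell_\nu$ be the affine function that agrees with $e_\nu$ at $0$ and $k$. By Lemma \ref{lem:chord},
\begin{equation}\label{eq:affine}
\abs{e_\nu(x)-\ell_\nu(x)}\le5M\qquad\text{for $0\le x\le k$ and $\nu=0,1$.}
\end{equation}

\smallskip

\noindent\textbf{Step 3: Estimating $b(I)$.} By \eqref{eq:values}, we have $e_0(0)=e_0(1)=0$, and so $\ell_0(1)=e_0(k)/k$. Taking $x=1$ in \eqref{eq:affine} gives
\begin{equation}\label{eq:bI}
\Big\lvert b(I)-\theta\binom k2\Big\rvert=\abs{e_0(k)}\le5kM.
\end{equation}

\smallskip

\noindent\textbf{Step 4: Estimating $P_b(I)$.} Set $\xi=\abs{S\cap I}=\sum_{i\in I}(1+\epsilon_i)/2$. Then $H_I=((2\xi-k)^2-k)/2$ is a function of $\xi$. So by \eqref{eq:values},
\[
P_b(I)=4\,\E[H_I\,u_1(\xi)].
\]
We have $\binom\xi2=\sum_{\{i,j\}\subseteq I}(1+\epsilon_i)(1+\epsilon_j)/4$, and $\ell_1(\xi)$ has degree at most one in the $\epsilon_i$. Orthonormality therefore gives
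\[
4\,\E\Big[H_I\binom\xi2\Big]=\binom k2,\qquad\E[H_I\,\ell_1(\xi)]=0,\qquad\E[H_I^2]=\binom k2.
\]
By \eqref{eq:affine} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:PI}
\Big\lvert P_b(I)-\theta\binom k2\Big\rvert=4\,\Big\lvert\E\big[H_I\,(e_1(\xi)-\ell_1(\xi))\big]\Big\rvert\le20M\binom k2^{1/2}.
\end{equation}
Finally, $k\ge3$ implies $k\le\frac32(k-1)$ and $\binom k2\le\frac34(k-1)^2$. Adding \eqref{eq:bI} and \eqref{eq:PI}, we obtain
\[
\abs{b(I)-P_b(I)}\le\Big(\frac{15}2+10\sqrt3\Big)(k-1)M\le25\,(k-1)M.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:boundary}
One can assign to each boundary divisor $\Delta_I$ of $\Mbar_{0,n}$ a class $\gamma_I\in\cA_{1,n}$, compatibly with the action of $S_n$, so that $\norm{\gamma_I}_1\le100\,w(I)$ and
\[
D=\sum(D\cdot\gamma_I)\,\Delta_I\qquad\text{for all $D\in\cA^1_n$.}
\]
\end{thm}

\begin{proof}
If $n=4$, there are three boundary points, each with $w(I)=1/3$, and we take $\gamma_I=\frac13[\Mbar_{0,4}]$. Suppose $n\ge5$. Let $b$ be a boundary function, and set $M=\norm{D_b}$. We first adjust $P_b$ so that Lemma \ref{lem:relation} applies. Set
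\[
P(I):=P_b(I)-\frac{\binom{\abs I}2}{\binom n2}\,P_b([n]).
\]
Then $P$ is a sum over pairs, and $P([n])=0$. Since $b([n])=0$, Proposition \ref{prop:estimate} gives $\abs{P_b([n])}\le25(n-1)M$. Applying the proposition again, for $\abs I=k\ge1$ we get
\begin{equation}\label{eq:adjusted}
\abs{b(I)-P(I)}\le25\,(k-1)\Big(1+\frac kn\Big)M.
\end{equation}

Let $Q$ be the boundary function obtained from $P$ in Lemma \ref{lem:relation}, and set $c=b-Q$. Then $D_c=D_b$. Suppose that $k=\abs I$ and $l=\abs{I^c}$ are both at least $2$. Since $b(I)=b(I^c)$ and $(k-1)+(l-1)=n-2$, we have
\[
c(I)=\frac{(l-1)\big(b(I)-P(I)\big)+(k-1)\big(b(I^c)-P(I^c)\big)}{n-2}.
\]
By \eqref{eq:adjusted} for $I$ and for $I^c$,
\begin{equation}\label{eq:cbound}
\abs{c(I)}\le25\,\frac{(k-1)(l-1)}{n-2}\Big(2+\frac{k+l}n\Big)M=75\,\frac{n-1}{n-2}\,w(I)\,M\le100\,w(I)\,M.
\end{equation}

The map $b\mapsto c$ is linear and $S_n$-equivariant. By \eqref{eq:cbound}, it sends $b$ to zero whenever $D_b=0$. So $c(I)$ is a linear function of the class $D_b$, and hence equals $D_b\cdot\gamma_I$ for a unique $\gamma_I\in\cA_{1,n}$. The bound on $\norm{\gamma_I}_1$ follows from \eqref{eq:cbound} and \eqref{eq:dual}.
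\end{proof}

\subsection{An inductive proof of Theorem D}

For a $d$-cycle $Z$ on $\Mbar_{0,n}$, let $Z^\sharp\in(\cA_{1,n})^{\otimes d}$ be the tensor that represents the multilinear form $(D_1,\ldots,D_d)\mapsto D_1\cdots D_d\cdot Z$. For $d=1$ this is the class of $Z$, and for $d=0$ it is the number $\deg Z$. For $z\in(\cA_{1,n})^{\otimes d}$, let $\norm z_1$ be the least value of $\sum\abs{a_{\Pi_1,\ldots,\Pi_d}}$ over all expressions
\[
z=\sum a_{\Pi_1,\ldots,\Pi_d}\,F_{\Pi_1}\otimes\cdots\otimes F_{\Pi_d}.
\]
This norm satisfies $\norm{z\otimes z'}_1\le\norm z_1\norm{z'}_1$.

\begin{thm}\label{thm:cycles}
Every effective $d$-cycle $Z$ on $\Mbar_{0,n}$ satisfies $\norm{Z^\sharp}_1\le100^d\,(\kappa^d\cdot Z)$.
\end{thm}

\begin{proof}
We use induction on $d$.

\noindent\textbf{Base case:} If $d=0$, both sides equal $\deg Z$.

\noindent\textbf{Inductive step:} Let $d\ge1$. By the triangle inequality, we may assume that $Z$ is an irreducible subvariety. Let $X\cong\prod_v\Mbar_{0,n_v}$ be the smallest closed boundary stratum containing $Z$. The boundary divisors of $X$ are the Cartier divisors $\Delta=\mathrm{pr}_v^*\Delta_I$, where $\Delta_I$ is a boundary divisor of a factor. For such a $\Delta$, let $w_\Delta$ be the number $w(I)$, computed on $\Mbar_{0,n_v}$. Let $\gamma_\Delta\in\cA_{1,n}$ be the class defined by $D\cdot\gamma_\Delta=D_v\cdot\gamma_I$, where $\gamma_I\in\cA_{1,n_v}$ is given by Theorem \ref{thm:boundary}. That theorem, together with Lemma \ref{lem:restrict}, \eqref{eq:kappa} and \eqref{eq:dual}, gives
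\[
D|_X=\sum_\Delta(D\cdot\gamma_\Delta)\,\Delta,\qquad
\kappa|_X=\sum_\Delta w_\Delta\,\Delta,\qquad
\norm{\gamma_\Delta}_1\le100\,w_\Delta.
\]

By the minimality of $X$, no $\Delta$ contains $Z$. So the intersection $Z_\Delta:=\Delta\cdot Z$, taken in $X$, is an effective $(d-1)$-cycle, possibly zero. For any divisor classes $D_1,\ldots,D_d$, we have
\[
D_1\cdots D_d\cdot Z=\sum_\Delta(D_1\cdot\gamma_\Delta)\,(D_2\cdots D_d\cdot Z_\Delta).
\]
In other words, $Z^\sharp=\sum_\Delta\gamma_\Delta\otimes Z_\Delta^\sharp$. By the inductive hypothesis,
\[
\norm{Z^\sharp}_1\le\sum_\Delta100\,w_\Delta\cdot100^{d-1}(\kappa^{d-1}\cdot Z_\Delta)=100^d\,(\kappa^d\cdot Z).\qedhere
\]
\end{proof}

\subsection{Theorem \ref{thm:Main} and its proof}

\begin{thm}\label{thm:Main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every effective curve $C$ on $\Mbar_{0,n}$ satisfies $\kappa\cdot C\le\norm{[C]}_1\le100\,(\kappa\cdot C)$.\label{it:Curves}
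\item For every such $C$ and every $D\in\cA^1_n$, we have $\abs{D\cdot C}\le100\norm D\,(\kappa\cdot C)$.\label{it:Inequality}
\item Suppose that $D\in\cA^1_n$ satisfies $\norm{D-t\kappa}<t/100$ for some rational $t>0$. Then $D$ is ample, and is a positive combination of the boundary divisors. This applies whenever $1\le D\cdot F\le1.02$ for all F-curves $F$.\label{it:Ample}
\item Suppose that the characteristic is not $2$, and let $g,n\ge0$ satisfy $g+n\ge4$. Let $D$ be a divisor class on $\Mbar_{g,n}$ that is positive on all one-dimensional boundary strata. If $j^*D$ satisfies the hypothesis of \ref{it:Ample}, then $D$ is ample.\label{it:Genus}
\end{enumerate}
\end{thm}

\begin{proof}
The lower bound in \ref{it:Curves} holds because $\norm\kappa=1$. The upper bound is the case $d=1$ of Theorem \ref{thm:cycles}. Item \ref{it:Inequality} follows from \ref{it:Curves} and \eqref{eq:dual}.

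For \ref{it:Ample}, set $D'=D-t\kappa$. By \ref{it:Inequality}, every effective curve $C$ satisfies
\[
D\cdot C\ge\big(t-100\norm{D'}\big)(\kappa\cdot C)\ge0,
\]
so $D$ is nef. The hypothesis on $D$ is an open condition. Hence $D$ lies in the interior of the nef cone, and is ample by Kleiman's theorem. By \eqref{eq:kappa} and Theorem \ref{thm:boundary},
\[
D=\sum\big(t\,w(I)+D'\cdot\gamma_I\big)\Delta_I,
\]
and the coefficient of $\Delta_I$ is at least $(t-100\norm{D'})\,w(I)>0$. If $1\le D\cdot F\le1.02$ for all $F$, take $t=1.01$. Then $\norm{D-t\kappa}\le0.01<t/100$.

For \ref{it:Genus}, we use \cite[Theorem 0.3]{GKM}: in characteristic different from $2$, a divisor class on $\Mbar_{g,n}$ is nef if it is nonnegative on all one-dimensional boundary strata and its pullback by $j$ is nef. By \ref{it:Ample}, the class $j^*D$ is ample. So both conditions hold for all classes sufficiently close to $D$. Thus $D$ lies in the interior of the nef cone, and is ample.
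\end{proof}

\end{document}
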